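\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\<{\langle}
\def\>{\rangle}
\def\cc{\mathsf{c}}
\def\sn{\mathsf{s}}
\def\bPhi{\overline{\Phi}}
\begin{document}

\title{Necessary and sufficient conditions for the regularization of measure solutions of the homogeneous Boltzmann equation with hard potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the homogeneous Boltzmann equation with hard potential in dimension $d\geq2$. The initial condition is a probability measure with finite energy, other than a Dirac mass, and the angular kernel $\beta$ is an arbitrary non-negative function with $\int\theta\beta(\theta)d\theta<\infty$. We characterize the kernels which regularize the solutions at once, in terms of the rate $N(\varepsilon)$ of the deflections larger than $\varepsilon$. All solutions have a density at all positive times if and only if $N(\varepsilon)\to\infty$. They have finite entropy if and only if $N(\varepsilon)/\ln\ln\frac1\varepsilon\to\infty$. They are bounded if and only if $N(\varepsilon)/\ln\frac1\varepsilon\to\infty$, and in this case they belong to the Schwartz space.
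\end{abstract}

\section{Introduction and main results}

The subject of this paper is the homogeneous Boltzmann equation in $\R^d$, $d\geq2$:
\begin{equation}
\partial_tf_t(v)=\int_{\R^d}dv_*\int_0^{\pi/2}\beta(\theta)d\theta\int d\omega\,|u|^\gamma\big(f_t(v')f_t(v'_*)-f_t(v)f_t(v_*)\big).\label{bo}
\end{equation}
Here $u=v-v_*$, and $d\omega$ is the uniform probability on the unit vectors orthogonal to $u$ (two points if $d=2$). With $\cc=\cos\frac\theta2$ and $\sn=\sin\frac\theta2$,
\[
v'=v-\sn^2u+\sn\cc|u|\omega,\qquad v'_*=v+v_*-v'.
\]
Our only hypothesis on the kernel is
\[
(H)\qquad \gamma\in(0,1],\qquad \beta\geq0\ \text{is measurable},\qquad \int_0^{\pi/2}\theta\beta(\theta)d\theta<\infty .
\]
No smoothness, monotonicity or pointwise bound is required of $\beta$. We put
\[
N(\varepsilon)=\int_\varepsilon^{\pi/2}\beta(\theta)d\theta .
\]

We write $\mu(\varphi)=\int\varphi\,d\mu$. A \emph{solution} is a weakly continuous family $(f_t)_{t\geq0}$ of probability measures, with constant momentum and constant finite energy, such that for $\varphi\in C_b^2(\R^d)$
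\begin{equation}
f_t(\varphi)=f_0(\varphi)+\int_0^tf_r(L_r\varphi)dr,\quad
L_r\varphi(v)=\int f_r(dv_*)\int\beta\,d\theta\int d\omega\,|u|^\gamma(\varphi(v')-\varphi(v)),\label{weak}
\end{equation}
and which satisfies the usual moment production estimates
\begin{equation}
\int|v|^pf_t(dv)\leq C_p(1+t^{-(p-2)/\gamma}),\qquad p\geq2,\ t>0.\label{mom}
\end{equation}
Lu and Mouhot \cite{LM} proved that such a solution starts from every probability measure with finite energy. We do not use uniqueness. Dirac masses are stationary, so we always suppose that $f_0$ is not a Dirac mass.

Our aim is to find out exactly which kernels turn $f_0$ into a function, and which turn it into a smooth function. Sufficient conditions are known for the power kernels $\beta(\theta)\asymp\theta^{-1-\nu}$. In dimension two, Bally and Fournier \cite{BF} and Bally \cite{B} obtained a density when $\nu<\frac\gamma{2\gamma+1}$, and \cite{B} gives pointwise upper bounds when $\nu<\frac\gamma{4\gamma+9}$. In dimension three, Fournier \cite{F} proved that the entropy becomes finite. Morimoto, Wang and Yang \cite{MWY} proved that the solution enters the Schwartz space (see also \cite{AMUXY}). Instantaneous smoothing of every measure other than a Dirac mass is known as Villani's conjecture. For Maxwell molecules ($\gamma=0$) it was proved in \cite{MY}, after the probabilistic works \cite{GM,F0}.

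Less is known for weaker singularities. For general non-integrable kernels, \cite{ADVW} gives a gain of compactness when the entropy is initially finite. Logarithmic singularities of Debye--Yukawa type are treated for Maxwell molecules in \cite{MUXY,BHRV}, and measure initial data for this family of kernels are the subject of the recent preprint \cite{TW}. To our knowledge, no condition on a general kernel has been shown to be both necessary and sufficient.

We consider three conditions, as $\varepsilon\to0$:
\[
(N_1)\quad N(\varepsilon)\to\infty,\qquad
(N_2)\quad\frac{N(\varepsilon)}{\ln\ln\frac1\varepsilon}\to\infty,\qquad
(N_3)\quad\frac{N(\varepsilon)}{\ln\frac1\varepsilon}\to\infty .
\]

\begin{theorem}\label{main}
Assume $(H)$ and let $(f_t)$ be a solution.

\textbf{A}. If $(N_1)$ holds, then $f_t(dv)=f_t(v)dv$ for every $t>0$. If $(N_1)$ fails and $f_0$ has an atom, then $f_t$ has an atom for every $t>0$.

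\textbf{B}. If $(N_2)$ holds, then $\int f_t|\ln f_t|dv<\infty$ for every $t>0$. If $(N_2)$ fails and $f_0$ has an atom, then, for all sufficiently small $t$, $f_t$ is not a function with finite entropy.

\textbf{C}. If $(N_3)$ holds, then $f_t$ belongs to the Schwartz space, locally uniformly in $t>0$. If $(N_3)$ fails and $f_0$ has an atom, then for every $p\in(1,\infty]$ there is $t_p>0$ such that $f_t\notin L^p$ for $t<t_p$.

\textbf{D}. If $\liminf_{\varepsilon\to0}N(\varepsilon)/\ln\frac1\varepsilon>0$, then for every $m$ there is $T_m<\infty$ such that $f_t\in C_b^m(\R^d)$ for $t>T_m$.
\end{theorem}

Thus $(N_3)$ is the exact range of validity of Villani's conjecture under $(H)$. Moreover, a kernel which instantly brings all solutions into some $L^p$, $p>1$, instantly makes them $C^\infty$. The three conditions have the same source: the part of $f_t$ which is still concentrated at scale $\delta$ has a mass governed by $e^{-tN}$, with $N$ evaluated at a power of $\delta$.

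\begin{theorem}\label{quant}
Assume $(H)$ and let $(f_t)$ be a solution.

\textbf{A}. If $(N_1)$ holds, then for every $t>0$ there are $c,C>0$ such that
\begin{equation}
\int_{\{f_t>\Lambda\}}f_t(v)dv\leq Ce^{-cN(\Lambda^{-1/(8d)})}+C\Lambda^{-1/(4d)},\qquad\Lambda\geq1.\label{up}
\end{equation}

\textbf{B}. If $f_0(\{v_0\})>0$, then for every $T>0$ there are $c,C>0$ such that
\begin{equation}
\int e^{-|v-v_0|/\delta}f_t(dv)\geq c\,e^{-CtN(\delta^4)}-e^{-1/(2\delta)},\qquad t\leq T,\ 0<\delta<1.\label{low}
\end{equation}
\end{theorem}

We also obtain upper bounds of the kind considered in \cite{B}.

\begin{corollary}\label{cor}
Assume $(H)$ and $(N_3)$. Let $t>0$ and suppose that $\int e^{a|v|^\lambda}f_t(dv)<\infty$ for some $a,\lambda>0$. Then for every $a'<a$ there is $C$ such that $f_t(v)\leq Ce^{-a'|v|^\lambda}$ for all $v$.
\end{corollary}

The solutions of \cite{LM} have such a moment with $\lambda=\gamma$ at every $t>0$.

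As an example take $\beta(\theta)\asymp\theta^{-1}(\ln\frac2\theta)^{2/\sigma-1}$ with $\sigma>0$. This is the angular kernel associated in \cite{MUXY} with the screened potential $r^{-1}e^{-r^\sigma}$ in dimension three. Here $N(\varepsilon)\asymp(\ln\frac1\varepsilon)^{2/\sigma}$. The entropy becomes finite at once for every $\sigma$, while instantaneous smoothing holds if and only if $\sigma<2$. For $\sigma=2$ (Gaussian screening) an atom remains unbounded for a while, and every given number of derivatives appears in finite time. For $\sigma<2$, optimizing (\ref{low}) in $\delta$ gives $\|f_t\|_\infty\geq c\exp(ct^{-\sigma/(2-\sigma)})$ for small $t$ when $f_0$ has an atom. So the polynomial blow-up in time found in \cite{B} does not extend to these kernels.

Hypothesis $(H)$ contains the power kernels with $\nu<1$, for which the first assertion of \textbf{C} is known in dimension three \cite{MWY}. We do not treat soft potentials or the case $\int\theta\beta=\infty$, and we do not track the dependence of the upper bounds on $t$.

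The conditions $(N_1)$ and $(N_3)$ have classical counterparts for L\'evy processes. An infinite, absolutely continuous L\'evy measure produces a density \cite[Section 27]{S}, and the Hartman--Wintner condition governs its smoothness \cite{HW,KS}. In our case the law of the jumps depends on the position and on the unknown measure $f_t$. The methods of \cite{BF,B,F} balance an approximation error against a regularization which is a power of a small parameter. When $N$ grows slowly no such power is available. We use two other arguments.

The first one is geometric. A collision with a fixed partner projects the velocity on a random line. By Marstrand's theorems, a first collision produces a law of dimension at least $d-1$, a second one a law of dimension $d$, and a third one a density. We show that the infinitely many grazing collisions which occur in between do not lower the dimension.

The second argument starts once $f_t$ is a function. It is an inequality of Lasota--Yorke type \cite{LY} for the linear flow generated by $L_t$: a Sobolev norm is damped by the factor $e^{-cN(\eta)t}$, up to a power of $1/\eta$ times a weak norm. We apply it to the dyadic pieces of $f_t$ and choose $\eta$ separately for each piece. This last step is a form of the balance argument of \cite{B}. We also borrow the change of variables of the cancellation lemma \cite{ADVW}, the smoothing by the gain term \cite{Li}, the $W^{1,1}$ estimates of \cite{DM} and Tanaka's parametrization \cite{T}. The use of a large Povzner constant to absorb the growth of $|u|^\gamma$ comes from Heydecker \cite{H}.

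In Section 2 we construct the linear flow. In Section 3 we prove the results stated above, starting from a lemma on dimensions and from the damping inequality. These are proved in Sections 4 and 5 respectively.

\section{Preliminary results}

In this section we assume $(H)$ and $(N_1)$, and we fix a solution and two times $0<t_0<T$. The constants $c,C$ may depend on these data and on the indices $k,m$ below, but never on the cutoff parameters $n$ and $\eta$. We write $C_0$ for constants which depend only on $d,\gamma,\beta$ and $m$. In particular, $C_0$ does not depend on $k$.

Let $\<v\>=(1+|v|^2)^{1/2}$ and $w_k(v)=\<v\>^k$. For $m\geq0$ we put
\[
\|g\|_{m,k}=\sum_{|\alpha|\leq m}\int w_k|\partial^\alpha g|,\qquad
\|g\|_{-1,k}=\sup\{g(\varphi):\varphi\in C^1,\ |\varphi|+|\nabla\varphi|\leq w_k\}.
\]
The derivatives are allowed to be measures, so $\|\cdot\|_{m,k}$ is lower semicontinuous for weak convergence. We fix a smooth probability density $\varrho$ supported in the unit ball and we put $g^\delta=g*\delta^{-d}\varrho(\cdot/\delta)$. For $\delta\leq1$,
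\begin{equation}
\|g^\delta\|_{m,k}\leq C\delta^{-m}\|g\|_{0,k},\qquad\|g-g^\delta\|_{-1,k}\leq C\delta\|g\|_{0,k}.\label{moll}
\end{equation}

There are $A,\varepsilon_0,c_0>0$, independent of $T$, such that
\begin{equation}
f_t(\{v_*:|v_*|\leq A,\ |v-v_*|\geq2\varepsilon_0\})\geq c_0\qquad\text{for all }v\in\R^d,\ t\geq t_0.\label{nc}
\end{equation}
Otherwise there would be $t_j\geq t_0$ and balls of radii tending to zero whose $f_{t_j}$-masses tend to one. The fourth moments are bounded by (\ref{mom}), so the variance of $f_{t_j}$ would tend to zero. But this variance is a positive constant.

We will use two elementary facts. First, for $\rho>0$ and a fixed angle $\vartheta$, write $x^\rho_\omega=\rho(x\cos\vartheta+|x|\omega\sin\vartheta)$ with $\omega\perp x$. The uniform law on the pairs of unit vectors which make the angle $\vartheta$ is symmetric. Hence, in polar coordinates,
\begin{equation}
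\iint F(x,x^\rho_\omega)\,d\omega\,dx=\rho^{-d}\iint F(y^{1/\rho}_\omega,y)\,d\omega\,dy.\label{cv}
\end{equation}
Second, near any $u\neq0$ we may choose a smooth orthonormal frame of $u^\perp$ which is homogeneous of degree zero. In this frame $|u|\omega$ is a smooth function of $u$, with derivatives of order $j$ bounded by $C_j|u|^{1-j}$. This is how we differentiate averages over $\omega$.

For $n\geq1$ we define
\[
\Phi(x)=\Phi_n(x)=\frac{x^\gamma}{1+x^\gamma/n},\qquad\bPhi(v)=\Phi(\<v\>),\qquad\beta_n=\beta1_{\{\theta>1/n\}}.
\]
The function $\Phi$ is increasing, concave and bounded, and $\Phi(0)=0$. Uniformly in $n$ we have $x^j|\Phi^{(j)}|\leq C_j\Phi$ and $\frac12\leq\bPhi(v)\leq\<v\>$. For a signed measure $h$ let
\[
L[h]\varphi(v)=\int h(dv_*)\int\beta_nd\theta\int d\omega\,\Phi(|u|)(\varphi(v')-\varphi(v)),\qquad L^n_t=L[f_t].
\]
Since $v'-v_*=\cc(\cc u+\sn|u|\omega)$, formula (\ref{cv}) shows that the adjoint of $L[h]$ is
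\[
Q[h]g(v)=\int h(dv_*)\int\beta_nd\theta\int d\omega\,\big(\Phi_\theta(|u|)g(v+\tau|u|\omega)-\Phi(|u|)g(v)\big),
\]
where $\tau=\tan\frac\theta2$ and $\Phi_\theta(x)=\cc^{-d}\Phi(x/\cc)$. Notice that
\begin{equation}
|\Phi_\theta-\Phi|+x|\Phi_\theta'-\Phi'|\leq C_0\theta^2\Phi.\label{canc}
\end{equation}
We put $Q_i[h]g=\partial_iQ[h]g-Q[h]\partial_ig$.

\begin{lemma}\label{basic}
Let $k\geq2$ and $t\in[t_0,T]$.

\textbf{A}. With $\lambda_{k,n}=\int(1-\cc^k)\beta_nd\theta$ we have $L^n_tw_k\leq(C-\lambda_{k,n}\bPhi)w_k$.

\textbf{B}. There is a positive linear operator $R_t$ such that, for $\varphi\in C^1$ with $|\nabla\varphi|\leq Cw_k$,
\[
|\nabla L^n_t\varphi-L^n_t\nabla\varphi|\leq R_t|\nabla\varphi|,\qquad R_tw_k\leq(C+C_0\bPhi)w_k.
\]

\textbf{C}. If $gw_k\in W^{1,1}$, then
\[
\|Q_i[h]g\|_{0,k}\leq C_0\|h\|_{0,0}\int|\nabla g|\bPhi w_k\,dv+C\|h\|_{0,k+1}\|g\|_{1,k}.
\]
\end{lemma}

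\textbf{Proof of A}. We have $|v'|^2=\cc^2|v|^2+\sn^2|v_*|^2+2\sn\cc|u|\,v_*\cdot\omega$. Hence $\<v'\>^2\leq\cc^2\<v\>^2+5\sn\<v\>\<v_*\>^2$, and
\[
w_k(v')-w_k(v)\leq-(1-\cc^k)w_k(v)+C\theta w_{k-1}(v)w_k(v_*).
\]
Since $\Phi$ is subadditive, $|\Phi(|u|)-\bPhi(v)|\leq\<v_*\>$. We multiply and integrate, using $(H)$, (\ref{mom}), $\bPhi w_{k-1}\leq w_k$ and $\lambda_{k,n}\leq C$.

\textbf{Proof of B}. If $|x-v_*|\leq|y-v_*|$, then $\<x\>\leq\<y\>+2\<v_*\>$, so that $w_k(x)\leq w_k(y)+Cw_{k-1}(y)w_k(v_*)$. It follows that
\begin{equation}
\Phi(|y-v_*|)w_k(x)\leq\bPhi(y)w_k(y)+Cw_k(y)w_{k+1}(v_*).\label{wt}
\end{equation}
The commutator in \textbf{B} is obtained by differentiating $\Phi(|u|)(\varphi(v+(v'-v))-\varphi(v))$ with respect to $u$ only. We have $|v'-v|\leq\theta|u|$, $|\nabla_u(v'-v)|\leq C_0\theta$ and $|u||\Phi'(|u|)|\leq C_0\Phi(|u|)$. So we may take
\[
R_t\psi(v)=C_0\int f_t(dv_*)\int\theta\beta_nd\theta\int d\omega\,\Phi(|u|)\Big(\psi(v')+\int_0^1\psi(v+\xi(v'-v))d\xi\Big).
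\]
Every $x$ on the segment $[v,v']$ satisfies $|x-v_*|\leq|u|$. We conclude by (\ref{wt}) with $y=v$.

\textbf{Proof of C}. We write the integrand of $Q[h]g$ as
\[
\Phi_\theta(|u|)\big(g(v+\tau|u|\omega)-g(v)\big)+(\Phi_\theta-\Phi)(|u|)g(v).
\]
By (\ref{canc}), its derivative with respect to $u$ is bounded by
\[
C_0\theta\Phi(|u|)\Big(|\nabla g|(v+\tau|u|\omega)+\int_0^1|\nabla g|(v+\xi\tau|u|\omega)d\xi+\frac{|g(v)|}{|u|}\Big).
\]
We integrate against $w_k(v)dv\,d\omega$. In the first two terms we take $y=v+\xi\tau|u|\omega$ as the new variable (with $\xi=1$ in the first one). This is (\ref{cv}) with $\rho\geq1$, and $|u|\leq|y-v_*|$, so (\ref{wt}) applies with $x=v$. In the last term we use $\Phi(|u|)/|u|\leq1+1/|u|$ and Hardy's inequality $\int|G|/|v-v_*|\,dv\leq\frac1{d-1}\int|\nabla G|dv$ with $G=gw_k$. This term is at most $C\theta\|g\|_{1,k}$. It remains to integrate against $\beta_nd\theta\,|h|(dv_*)$. $\square$

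\medskip
The number $\lambda_{k,n}$ increases with $k$ and $n$, and under $(N_1)$ it tends to infinity when both do. \emph{Therefore $\lambda_{k,n}$ exceeds any given $C_0$ for all large $k$ and $n$.}

For fixed $n$, $L^n_t$ is the generator of a jump process with bounded rates. We denote its transition kernels by $P^n_{r,t}$. Thus $\varphi_r=P^n_{r,t}\varphi$ solves $-\partial_r\varphi_r=L^n_r\varphi_r$ with $\varphi_t=\varphi$, and $g_t=P^{n*}_{r,t}g$ solves $\partial_tg_t=Q[f_t]g_t$ with $g_r=g$. For fixed $n$ the generators are bounded on each of the weighted spaces used below. So these equations are solved there by Picard iteration, and the norms which we estimate are finite a priori.

\begin{proposition}\label{flow}
There are $k_0,n_0$ such that the following holds for $k\geq k_0$, $n\geq n_0$ and $t_0\leq r\leq t\leq T$.

\textbf{A}. $\|P^{n*}_{r,t}g\|_{0,k}\leq C\|g\|_{0,k}$ and $\|P^{n*}_{r,t}g\|_{-1,k}\leq C\|g\|_{-1,k}$.

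\textbf{B}. $\int|P^{n*}_{r,t}g|^2w_k\,dv\leq C\int g^2w_k\,dv$.

\textbf{C}. There are Markov kernels $P_{r,t}$ such that $P^n_{r,t}\varphi\to P_{r,t}\varphi$ locally uniformly, for every $\varphi\in C^1_b$. Moreover $f_t=P^*_{r,t}f_r$.
\end{proposition}

\textbf{Proof of A}. Lemma \ref{basic}.A gives $P^n_{r,t}w_k\leq Cw_k$, which is the first estimate. For $k,n$ large we also have $(L^n_r+R_r)w_k\leq Cw_k$. Choose $b=b(n)$ such that $L^n_r+b$ is a positive operator. By Lemma \ref{basic}.B, the function $\psi_r=e^{b(t-r)}|\nabla\varphi_r|$ satisfies
\[
\psi_r\leq|\nabla\varphi|+\int_r^t(L^n_s+b+R_s)\psi_s\,ds.
\]
Gronwall's lemma gives $\sup(\psi_r/w_k)\leq e^{(b+C)(t-r)}\sup(|\nabla\varphi|/w_k)$, and $b$ cancels. So
\begin{equation}
|\nabla\varphi|\leq w_k\quad\Longrightarrow\quad|\nabla P^n_{r,t}\varphi|\leq Cw_k.\label{lip}
\end{equation}
The second estimate follows by duality.

\textbf{Proof of B}. With $Q=Q[f_t]$, the inequality $2g(v)g(y)\leq g(v)^2+g(y)^2$ gives $2gQg\leq Q(g^2)+g^2Q1$. By (\ref{canc}), $Q1\leq C+C_0\bPhi$. Hence, for $k,n$ large,
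\[
\frac d{dt}\int g_t^2w_k\leq\int g_t^2(L^n_tw_k+w_kQ1)\leq C\int g_t^2w_k .
\]

\textbf{Proof of C}. We have $0\leq x^\gamma-\Phi(x)\leq x^{2\gamma}/n$. So $|\nabla\psi|\leq w_k$ implies
\[
|(L_s-L^n_s)\psi|\leq C\epsilon_nw_{k+3},\qquad\epsilon_n=\frac1n+\int_0^{1/n}\theta\beta\,d\theta\to0.
\]
By (\ref{lip}) and \textbf{A}, for $\varphi\in C_b^1$,
\[
|P^{n'}_{r,t}\varphi-P^n_{r,t}\varphi|=\Big|\int_r^tP^{n'}_{r,s}(L^{n'}_s-L^n_s)P^n_{s,t}\varphi\,ds\Big|\leq C_\varphi(\epsilon_n+\epsilon_{n'})w_{k+3}.
\]
The measures $P^n_{r,t}(v,\cdot)$ are tight by \textbf{A}, so the limit is given by a Markov kernel. On $[t_0,T]$, by $(H)$ and (\ref{mom}), equation (\ref{weak}) extends to $C^1$ functions with polynomially bounded gradient. By Fubini's theorem it extends to the time dependent function $\varphi_s=P^n_{s,t}\varphi$. This gives
\[
f_t(\varphi)-f_r(P^n_{r,t}\varphi)=\int_r^tf_s\big((L_s-L^n_s)\varphi_s\big)ds=O(\epsilon_n).\qquad\square
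\]

\section{Proof of Theorem \ref{main}}

For a finite positive measure $\mu$ on a Euclidean space, we write $\dim\mu\geq a$ if $\mu(S)=0$ for every Borel set $S$ of Hausdorff dimension less than $a$. For $v_*\in\R^d$ we denote by $J(\mu,v_*)$ the image of the measure $1_{\{v\neq v_*\}}\mu(dv)\,d\theta\,d\omega$ under $(v,\theta,\omega)\mapsto v'$. The following lemma is proved in Section 4.

\begin{lemma}\label{dim}
\textbf{A}. Assume $(N_1)$ and let $0<r\leq t$, $0<a\leq d$. If $\dim\mu\geq a$, then $\dim P^*_{r,t}\mu\geq a$. If $\mu$ is absolutely continuous, so is $P^*_{r,t}\mu$.

\textbf{B}. For every $\mu$ and $v_*$ we have $\dim J(\mu,v_*)\geq d-1$. If $\dim\mu\geq1$, then $\dim J(\mu,v_*)\geq d$. If $\dim\mu\geq d$, then $J(\mu,v_*)$ is absolutely continuous.
\end{lemma}

\textbf{Proof of the first assertion of Theorem \ref{main}.A}. Fix $0<t_0<t$ and $\eta\in(0,1)$. Define
\[
M_r\varphi(v)=\int f_r(dv_*)\int_\eta^{\pi/2}\beta\,d\theta\int d\omega\,\Phi_1(|u|)\varphi(v').
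\]
By (\ref{nc}), $M_r1\geq cN(\eta)$. Let $n>1/\eta$ and $f^n_r=P^{n*}_{t_0,r}f_{t_0}$. Let $h_r$ solve $\partial_rh_r=(L^n_r-M_r)^*h_r$ with $h_{t_0}=f_{t_0}$. Since $\Phi_1\leq\Phi_n$, the operator $L^n_r-M_r$ generates a jump process killed at rate $M_r1$. So $h_r\geq0$, and the mass of $h_t$ is at most $e^{-cN(\eta)(t-t_0)}$. Duhamel's formula reads
\[
f^n_t=h_t+\int_{t_0}^tP^{n*}_{r,t}M_r^*h_r\,dr.
\]
The same formula at earlier times shows that $h_r\leq f^n_r$. Hence, for $\varphi\in C^1_b$ with $0\leq\varphi\leq1$,
\[
f^n_t(\varphi)\leq e^{-cN(\eta)(t-t_0)}+\int_{t_0}^tf^n_r(M_rP^n_{r,t}\varphi)dr.
\]
By Proposition \ref{flow}.C, $f^n_r\to f_r$ weakly. The functions $M_rP^n_{r,t}\varphi$ are continuous and uniformly bounded, and they converge locally uniformly. We let $n\to\infty$. Then we let $\varphi$ decrease to the indicator function of a compact set and use inner regularity. We obtain, for every Borel set $S$,
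\begin{equation}
f_t(S)\leq e^{-cN(\eta)(t-t_0)}+\int_{t_0}^t(P^*_{r,t}M_r^*f_r)(S)\,dr.\label{key}
\end{equation}
Notice that $M_r^*f_r$ vanishes on every set which is null for all the measures $J(f_r,v_*)$, $v_*\in\R^d$.

We use (\ref{key}) three times. If $S$ has dimension less than $d-1$, the integral vanishes by Lemma \ref{dim}. Letting $\eta\to0$ and using $(N_1)$ we get $f_t(S)=0$. So $\dim f_t\geq d-1\geq1$ for every $t>0$. With this information, the integral vanishes whenever $S$ has dimension less than $d$. So $\dim f_t\geq d$ for every $t>0$. Now the integral vanishes whenever $S$ is Lebesgue negligible, and $f_t$ is absolutely continuous. $\square$

\medskip
The other positive results follow from the next proposition. It is proved in Section 5, using the absolute continuity which we have just obtained.

\begin{proposition}\label{damp}
Assume $(N_1)$. For every $m\geq0$ there are $k_m,n_m$ with the following property. Let $k\geq k_m$ and $k'=k+m+d+1$. If $m\geq2$, suppose that $\sup_{t_0\leq r\leq T}\|f_r\|_{m-1,k+m}<\infty$. Then there are $c,C>0$, with $c$ independent of $T$, such that
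\begin{equation}
\|P^{n*}_{t_0,t}g\|_{m,k}\leq Ce^{-cN(\eta)(t-t_0)}\|g\|_{m,k'}+C\eta^{-m-2}\|g\|_{-1,k'}\label{ly}
\end{equation}
for $t\in[t_0,T]$, $n\geq n_m$, $\frac1n\leq\eta\leq1$ and every $g\in W^{m,1}$ with $\|g\|_{m,k'}<\infty$.
\end{proposition}

By lower semicontinuity, (\ref{ly}) holds for $P^*_{t_0,t}$ and every $\eta\in(0,1]$. The same is true of Proposition \ref{flow}.B.

\medskip
\textbf{Proof of Theorem \ref{quant}.A and of the first assertion of Theorem \ref{main}.B}. Take $t_0=t/2$ and write
\[
f_t=P^*_{t_0,t}(f_{t_0}-f_{t_0}^\delta)+P^*_{t_0,t}f_{t_0}^\delta.
\]
We use (\ref{ly}) with $m=0$ and $\eta=\delta^{1/4}$, together with (\ref{moll}). The first term has $L^1$ norm at most $Ce^{-cN(\delta^{1/4})}+C\delta^{1/2}$. By Proposition \ref{flow}.B, the second one has $L^2$ norm at most $C\delta^{-d/2}$. The set $\{f_t>\Lambda\}$ has measure at most $1/\Lambda$, so
\[
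\int_{\{f_t>\Lambda\}}f_t\,dv\leq Ce^{-cN(\delta^{1/4})}+C\delta^{1/2}+C\delta^{-d/2}\Lambda^{-1/2}.
\]
The choice $\delta=\Lambda^{-1/(2d)}$ gives (\ref{up}). Under $(N_2)$, the right hand side of (\ref{up}) is $O((\ln\Lambda)^{-2})$. Therefore
\[
\int f_t\ln_+f_t\,dv=\int_1^\infty\frac{d\Lambda}\Lambda\int_{\{f_t>\Lambda\}}f_t\,dv<\infty.
\]
The negative part of $f_t\ln f_t$ is integrable because the energy is finite. $\square$

\medskip
\textbf{Proof of the first assertion of Theorem \ref{main}.C and of Theorem \ref{main}.D}. Let $\ell=\liminf N(\varepsilon)/\ln\frac1\varepsilon\in(0,\infty]$. We prove by induction on $m\geq1$ that for every $k$ there is $t_{m,k}<\infty$ such that $\|f_t\|_{m,k}$ is locally bounded on $(t_{m,k},\infty)$, and that $t_{m,k}=0$ if $\ell=\infty$. By Sobolev's embedding this gives both assertions.

We may suppose $k\geq k_m$. Take any $t_0>0$ if $m=1$, and any $t_0>t_{m-1,k+m}$ if $m\geq2$. Then Proposition \ref{damp} applies for every $T$. With $\delta_j=2^{-j}$ we put
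\[
g_0=f_{t_0}^{\delta_0},\qquad g_j=f_{t_0}^{\delta_j}-f_{t_0}^{\delta_{j-1}}\quad(j\geq1).
\]
By (\ref{moll}), $\|g_j\|_{m,k'}\leq C2^{jm}$ and $\|g_j\|_{-1,k'}\leq C2^{-j}$. The series $\sum_jg_j$ converges to $f_{t_0}$ in $L^1$, so $f_t=\sum_jP^*_{t_0,t}g_j$. We apply (\ref{ly}) to $g_j$ with $\eta_j=2^{-j/(2m+4)}$ and obtain
\[
\|f_t\|_{m,k}\leq C\sum_{j\geq0}\Big(2^{jm}e^{-cN(\eta_j)(t-t_0)}+2^{-j/2}\Big),\qquad t_0\leq t\leq T.
\]
The series converges, locally uniformly in $t$, as soon as $c\ell(t-t_0)>m(2m+4)$. Since $c$ does not depend on $T$, this gives a finite $t_{m,k}$. If $\ell=\infty$, every $t>t_0$ is allowed and $t_0>0$ is arbitrary. $\square$

\medskip
\textbf{Proof of Corollary \ref{cor}}. On the ball $D$ of centre $v$ and radius one, for $m>d$, the Gagliardo--Nirenberg inequality gives
\[
f_t(v)\leq C\|f_t\|_{L^1(D)}^{1-d/m}\|f_t\|_{W^{m,1}(D)}^{d/m}\leq C_m\exp\big(-a(1-\tfrac dm)(|v|-1)_+^\lambda\big).
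\]
We take $m$ large. $\square$

\medskip
\textbf{Proof of Theorem \ref{quant}.B}. Here $(N_1)$ is not assumed. Let $\varphi(v)=\exp(-\<(v-v_0)/\delta\>)$. Then $|\nabla^j\varphi|\leq C\delta^{-j}\varphi$ for $j=1,2$, and $\varphi(x)\leq e\varphi(v)$ if $|x-v|\leq\delta$. If $\theta\<u\>\leq\delta$, we use Taylor's formula and $\int(v'-v)d\omega=-\sn^2u$. Otherwise we use $\varphi(v')\geq0$. In both cases
\[
\int(\varphi(v')-\varphi(v))d\omega\geq-C\varphi(v)\min\{1,(\theta\<u\>/\delta)^2\}.
\]
For $\theta>\delta^4$ we bound the minimum by one. For $\theta\leq\delta^4$ we bound it by
\[
(\theta\<u\>/\delta)^{2-\gamma/2}\leq\theta^{3/2}\delta^{-2}\<u\>^{2-\gamma/2}\leq\theta\<u\>^{2-\gamma/2}.
\]
By $(H)$ and by (\ref{mom}) with $p=2+\gamma/2$,
\[
L_t\varphi(v)\geq-C(N(\delta^4)+1+t^{-1/2})\<v\>^3\varphi(v).
\]
Considering separately $|v-v_0|\leq1$ and $|v-v_0|>1$, we see that $\<v\>^3\varphi(v)\leq C(\varphi(v)+e^{-1/(2\delta)})$. So $y(t)=f_t(\varphi)+e^{-1/(2\delta)}$ satisfies
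\[
y'\geq-C(N(\delta^4)+1+t^{-1/2})y,\qquad y(0)\geq f_0(\{v_0\})/e.
\]
We integrate, and (\ref{low}) follows because $\varphi(v)\leq e^{-|v-v_0|/\delta}$. $\square$

\medskip
\textbf{Proof of the negative assertions of Theorem \ref{main}}. Let $v_0$ be an atom of $f_0$ and put $\psi_\delta(v)=e^{-|v-v_0|/\delta}$.

If $N$ is bounded, we let $\delta\to0$ in (\ref{low}) and obtain $f_t(\{v_0\})>0$.

If $(N_2)$ fails, there are $b<\infty$ and a sequence $\delta\to0$ along which $N(\delta^4)\leq b\ln\ln\frac1\delta$. We use (\ref{low}) with $T=1$. If $t\leq1$ and $Cbt<1$, then $f_t(\psi_\delta)\ln\frac1\delta\to\infty$ along this sequence. On the other hand, $xy\leq x\ln_+x+e^y-1$ for $x,y\geq0$, and $\delta^{-\psi_\delta}-1\leq\psi_\delta/\delta$ by convexity. So, if $f_t$ is a function,
\[
f_t(\psi_\delta)\ln\frac1\delta\leq\int f_t\ln_+f_t\,dv+C\delta^{d-1}.
\]
Hence its entropy is infinite.

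If $(N_3)$ fails, then $N(\delta^4)\leq b\ln\frac1\delta$ along a sequence $\delta\to0$. Along this sequence $f_t(\psi_\delta)\geq c\delta^{Cbt}-e^{-1/(2\delta)}$ for $t\leq1$. H\"older's inequality gives $f_t(\psi_\delta)\leq C'\|f_t\|_p\,\delta^{d(1-1/p)}$. So $f_t\notin L^p$ if $t\leq1$ and $Cbt<d(1-1/p)$. $\square$

\section{Appendix: Collisions and Hausdorff dimension}

We prove Lemma \ref{dim}. We use three classical results, which can be found in \cite[Chapters 6--9]{Ma}. We denote the Hausdorff measures by $\mathcal H^a$ and we put $I_a(\mu)=\iint|x-y|^{-a}\mu(dx)\mu(dy)$. Recall that $I_a(\mu)<\infty$ implies $\dim\mu\geq a$.

\begin{itemize}
\item[(G1)] If $\dim\mu\geq a$ and $0<a'<a$, then $\mu$ is a countable sum of compactly supported measures $\mu_j$ with $\mu_j(B(x,\rho))\leq C_j\rho^{a'}$ for all $x,\rho$. Indeed, the set where $\limsup_{\rho\to0}\rho^{-a'}\mu(B(x,\rho))=\infty$ is $\mathcal H^{a'}$-negligible, hence $\mu$-negligible. Each $\mu_j$ has finite energy $I_{a''}$ for $a''<a'$.

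\item[(G2)] (Projection theorem of Marstrand and Kaufman.) Let $\mu$ be compactly supported and let $\mu_e$ be its image under $x\mapsto x\cdot e$, $e\in S^{d-1}$. If $0<a<1$ and $I_a(\mu)<\infty$, then $I_a(\mu_e)<\infty$ for almost every $e$. If $I_1(\mu)<\infty$, then $\mu_e$ is absolutely continuous for almost every $e$.

\item[(G3)] (Slicing inequality, applied to the radial projection.) Let $S_e=\{\rho>0:\rho e\in S\}$. If $a\geq0$ and $\mathcal H^{d-1+a}(S)=0$, then $\mathcal H^a(S_e)=0$ for almost every $e$. For $a=0$ this means that $S_e$ is empty.
\end{itemize}

\textbf{Proof of Lemma \ref{dim}.A}. An absolutely continuous measure is a countable sum of measures with bounded, compactly supported densities. By Proposition \ref{flow}.B, $P^*_{r,t}$ maps each of them into $L^2$. This proves the second assertion.

Let now $\dim\mu\geq a$, let $S$ have dimension less than $a$, and choose $a_1,a_2$ with $\dim S<a_1<a_2<a$. By (G1) we may suppose that $\mu$ has compact support and $\mu(B(x,\rho))\leq C\rho^{a_2}$. Then $\mu^\delta\leq C\delta^{a_2-d}$, and Proposition \ref{flow}.B gives
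\[
\|P^*_{r,t}\mu^\delta\|_2\leq C\delta^{(a_2-d)/2}.
\]
Since $\mathcal H^{a_1}(S)=0$, for every $j_0$ we can cover $S$ by sets $U_j$, $j\geq j_0$, where $U_j$ is a union of at most $2^{ja_1}$ balls of radius $2^{-j}$. Take a smooth $\varphi_j$ with $1_{U_j}\leq\varphi_j\leq1$ and $|\nabla\varphi_j|\leq C2^j$, which vanishes outside the doubled balls. By (\ref{moll}) and Proposition \ref{flow}.A,
\begin{align*}
(P^*_{r,t}\mu)(U_j)&\leq(P^*_{r,t}\mu^\delta)(\varphi_j)+|(P^*_{r,t}(\mu-\mu^\delta))(\varphi_j)|\\
&\leq C\delta^{(a_2-d)/2}2^{j(a_1-d)/2}+C\delta2^j.
\end{align*}
We take $\delta=2^{-j(1+\epsilon)}$, with $\epsilon>0$ such that $(1+\epsilon)(d-a_2)<d-a_1$. Both terms decay geometrically in $j$. Summing over $j\geq j_0$ and letting $j_0\to\infty$ we get $(P^*_{r,t}\mu)(S)=0$. $\square$

\medskip
\textbf{Proof of Lemma \ref{dim}.B}. By translation we may take $v_*=0$, so that $u=v$. Let $e=\cc\,v/|v|+\sn\,\omega$. This is a unit vector, $v\cdot e=\cc|v|>0$, and
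\[
v'=(v\cdot e)\,e.
\]
For fixed $v$, the image of $d\theta\,d\omega$ under $(\theta,\omega)\mapsto e$ is absolutely continuous with respect to the surface measure $de$. Therefore
\[
\int_{S^{d-1}}\mu_e(S_e)\,de=0\quad\Longrightarrow\quad J(\mu,0)(S)=0.
\]
If $\dim S<d-1$, then almost every $S_e$ is empty by (G3). This is the first assertion.

Suppose that $\dim\mu\geq1$ and $\dim S<d$. By (G3) there is $a<1$ such that $\dim S_e<a$ for almost every $e$. By (G1) and (G2), $\dim\mu_e\geq a$ for almost every $e$. So $\mu_e(S_e)=0$ for almost every $e$.

Finally, suppose that $\dim\mu\geq d$ and that $S$ is Lebesgue negligible. Since $d>1$, (G1) and (G2) show that almost every $\mu_e$ is absolutely continuous. By Fubini's theorem almost every $S_e$ is negligible, and again $\mu_e(S_e)=0$. $\square$

\section{Appendix 2: The damping inequality}

We prove Proposition \ref{damp}. We write $g_t=P^{n*}_{t_0,t}g$ and $w=w_k$. By density we may suppose that $g\in C_c^\infty$.

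\medskip
\textbf{Step 1: the differentiated equation}. The bilinear map $(h,g)\mapsto Q[h]g$ commutes with translations, and so does $Q_i$. Hence $\partial_jQ_i[h]g=Q_i[\partial_jh]g+Q_i[h]\partial_jg$. By induction on $|\alpha|$, for $|\alpha|\leq m$,
\[
\partial_t\partial^\alpha g_t=Q[f_t]\partial^\alpha g_t+E_\alpha .
\]
Here $E_0=0$, and $E_\alpha$ is a linear combination, with integer coefficients depending only on $\alpha$, of terms
\[
Q_i[\partial^{\alpha'}f_t]\partial^{\alpha''}g_t,\qquad|\alpha'|+|\alpha''|=|\alpha|-1.
\]
At most $m-1$ derivatives fall on $f_t$. We put
\[
y=\|g_t\|_{m,k},\qquad Y=\sum_{|\alpha|\leq m}\int|\partial^\alpha g_t|\bPhi w\,dv,
\]
and $z=\|g_t\|_{m-1,k+1}$ if $m\geq2$, $z=0$ if $m\leq1$. We apply Lemma \ref{basic}.C. The terms with $\alpha'=0$ have $\|\cdot\|_{0,k}$ norm at most $C_0Y+Cy$, because $f_t$ has mass one. In the other terms $|\alpha''|\leq m-2$, and their norm is at most $Cz$ by the hypothesis on $f_t$. So
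\begin{equation}
\sum_{|\alpha|\leq m}\|E_\alpha\|_{0,k}\leq C_0Y+Cy+Cz.\label{err}
\end{equation}
Since $\bPhi\leq n$, the same estimates show that, for fixed $n$, $Q[f_t]$ is bounded on the weighted $W^{m,1}$ space. This justifies the computation.

Let $K$ be a positive integral operator whose kernel is dominated by the jump kernel of $L^n_t$. Then $L^n_t-K$ is a positive operator minus a multiplication operator. So, for every $G$,
\[
\int\mathrm{sgn}(G)\,(Q[f_t]G)\,w\,dv\leq\int|G|(L^n_tw-Kw)dv+\|K^*G\|_{0,k}.
\]
We choose $k_m\geq k_0$ and $n_m\geq n_0$, non-decreasing in $m$, such that $\lambda_{k,n}$ exceeds the constant $C_0$ of (\ref{err}) for $k\geq k_m$, $n\geq n_m$. By Lemma \ref{basic}.A the term $C_0Y$ is absorbed, and
\begin{equation}
y'\leq Cy+Cz+\sum_{|\alpha|\leq m}\Big(\|K^*\partial^\alpha g_t\|_{0,k}-\int|\partial^\alpha g_t|\,Kw\,dv\Big).\label{ode}
\end{equation}

\medskip
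\textbf{Step 2: the set $\{f_t:t_0\leq t\leq T\}$ is relatively compact in $L^1$}. We use (\ref{ode}) with $m=1$ and $K=0$, and we let $n\to\infty$. For $\phi\in C_c^\infty$ this shows that $P^*_{t_0,t}\phi$, $t\in[t_0,T]$, is bounded for $\|\cdot\|_{1,k}$. So this family is relatively compact in $L^1$. We know that $f_{t_0}\in L^1$, and
\[
\|f_t-P^*_{t_0,t}\phi\|_1\leq\|f_{t_0}-\phi\|_1.
\]
The right hand side can be made arbitrarily small, so $\{f_t\}$ is totally bounded.

\medskip
\textbf{Step 3: the choice of $K$}. Let $A,\varepsilon_0$ be as in (\ref{nc}). Let $\zeta:[0,\infty)\to[0,1]$ be smooth, with $\zeta=0$ on $[0,\varepsilon_0]$ and $\zeta=1$ on $[2\varepsilon_0,\infty)$. For a function $\chi$ which vanishes outside $\{|v_*|\leq A+1\}$ we put
\[
K[\chi]\varphi(v)=\int\chi(v_*)dv_*\int_\eta^{\pi/2}\beta\,d\theta\int d\omega\,(\zeta\Phi)(|u|)\varphi(v').
\]
We take $K=K[\bar f_t]$ with $\bar f_t=f_t1_{\{|v_*|\leq A\}}$. This choice is allowed because $\eta\geq1/n$.

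For $|v_*|\leq A+1$ the weights $w(v')$ and $w(v)$ are comparable, because $|u|/\sqrt2\leq|v'-v_*|\leq|u|$. Moreover $\Phi(|u|)\leq C\bPhi(v)$, and $\Phi(|u|)\geq c\bPhi(v)$ if in addition $|u|\geq2\varepsilon_0$. With (\ref{nc}) this gives
\begin{equation}
Kw\geq3c_1N(\eta)\bPhi w,\qquad\|K[\chi]^*G\|_{0,k}\leq C_1\|\chi\|_1N(\eta)\int|G|\bPhi w\,dv.\label{K}
\end{equation}
The constants $c_1,C_1>0$ do not depend on $T$. By Step 2 we can fix $\delta\in(0,1)$ such that $\chi_t=\bar f_t^{\,\delta}$ satisfies $C_1\|\bar f_t-\chi_t\|_1\leq c_1$ for all $t\in[t_0,T]$. The derivatives of $\chi_t$ are bounded uniformly in $t$. We write $K=K[\chi_t]+K[\bar f_t-\chi_t]$ and use $\bPhi\geq\frac12$. Then (\ref{ode}) and (\ref{K}) yield
\begin{equation}
y'\leq(C-c_1N(\eta))y+Cz+\sum_{|\alpha|\leq m}\|K[\chi_t]^*\partial^\alpha g_t\|_{0,k}.\label{ode2}
\end{equation}

\medskip
\textbf{Step 4: the operator $K[\chi_t]$ is regularizing}. Fix $\theta\geq\eta$ and $v$. We have $v'=v-\sn\xi$ with $\xi=\sn u-\cc|u|\omega$. We use (\ref{cv}) with $\rho=1$ to take $\xi$ as the new variable. Then $u=\sn\xi+\cc|\xi|\omega$ with $\omega\perp\xi$, so that $|u|=|\xi|$ and $v_*=v'-\cc|\xi|\omega$. Consequently
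\[
\int\chi_t(v_*)dv_*\int d\omega\,(\zeta\Phi)(|u|)\varphi(v')=\sn^{-d}\int\varphi(x)H\Big(x,\frac{v-x}\sn\Big)dx,
\]
where
\[
H(x,\xi)=(\zeta\Phi)(|\xi|)\int_{\omega\perp\xi}\chi_t(x-\cc|\xi|\omega)d\omega.
\]
The function $H$ vanishes for $|\xi|\leq\varepsilon_0$. So it is smooth, and $|\nabla_\xi^jH|\leq C\<\xi\>$ for $j\leq m+1$. On the support of the integrand we have $|\xi|=|u|\leq|v|+A+1$, and hence $\<x\>\leq C\<v\>$. Each derivative in $v$ costs a factor $1/\sn\leq C/\eta$. Also $N(\eta)\leq C/\eta$ by $(H)$. Therefore, if $|\varphi|\leq w_k$,
\[
|\nabla^jK[\chi_t]\varphi|\leq C\eta^{-j-1}w_{k+d+1},\qquad j\leq m+1.
\]
We integrate by parts and use Proposition \ref{flow}.A. For $|\alpha|\leq m$,
\begin{align*}
\|K[\chi_t]^*\partial^\alpha g_t\|_{0,k}&=\sup_{|\varphi|\leq w_k}|g_t(\partial^\alpha K[\chi_t]\varphi)|\\
&\leq C\eta^{-m-2}\|g_t\|_{-1,k+d+1}\leq C\eta^{-m-2}\|g\|_{-1,k'}.
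\end{align*}

\medskip
\textbf{Step 5: conclusion}. Inequality (\ref{ode2}) becomes
\[
y'\leq(C-c_1N(\eta))y+Cz+C\eta^{-m-2}\|g\|_{-1,k'}.
\]
If $m\leq1$, then $z=0$ and Gronwall's lemma gives (\ref{ly}). If $m\geq2$, we argue by induction and apply (\ref{ly}) to the pair $(m-1,k+1)$. Its hypothesis is satisfied, and it has the same $k'$. So, for some $c_2>0$ independent of $T$,
\[
z\leq Ce^{-c_2N(\eta)(t-t_0)}\|g\|_{m,k'}+C\eta^{-m-1}\|g\|_{-1,k'}.
\]
Gronwall's lemma now gives (\ref{ly}) with $c=c_1\wedge c_2$. $\square$

\end{document}
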